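\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\height}{height}
\def\sym{\mathcal R_s}
\def\O{\mathcal O}
\def\K{\mathcal K}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\fc{\mathfrak c}
\def\fC{\mathfrak C}
\def\fa{\mathfrak a}

\begin{document}

\title{Symbolic Rees algebras and fourfold flips in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a height one prime of a four-dimensional normal affine domain of
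characteristic $p>5$. Suppose that $P$ defines a purely log terminal divisor
and that the canonical class is proportional to the class of $P$. We show
that if the symbolic Rees algebra of $P$ is Noetherian, then so is that of
its inverse. The ring need not be F-pure. It follows that pl-flips exist for
fourfolds of characteristic $p>5$ and, if log resolutions exist in dimension
four, that all flips of $\Q$-factorial klt fourfolds exist.
\end{abstract}

\maketitle

\section{Introduction}

K.-i.~Watanabe \cite{Wa} and A.~K.~Singh \cite{Si} studied the symbolic Rees
algebra $\sym(I)=\bigoplus_{n\ge0}I^{(n)}$ of a divisorial ideal $I$ in
characteristic $p$. Their theorems take as a hypothesis that certain algebras
of this kind are finitely generated. As is recalled in \cite{Si}, finite
generation holds over rational singularities of dimension two \cite{Li} and
over complex Gorenstein rational singularities of dimension three \cite{Ka},
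but not over all rational singularities \cite{Cu}. It is expected to hold
over klt singularities, where it includes the existence of flips. In
characteristic zero this is a theorem \cite{BCHM,HM}. In characteristic $p$,
flips exist in dimension three when $p\ge5$, see \cite{HX,Bi,HW1}.

In this paper we treat dimension four. We write $P^*$ for the inverse of a
divisorial ideal $P$. Our main result is:

\begin{theorem}\label{main}
Let $A$ be a normal domain of dimension four, finitely generated over an
algebraically closed field of characteristic $p>5$. Let $P$ be a height one
prime, let $S=V(P)\subset Z=\Spec A$, and let $T$ be the normalization of
$S$. Assume that
\begin{enumerate}
\item[(a)] for some effective $\Q$-divisor $B$ not containing $S$, the
divisor $K_Z+S+B$ is $\Q$-Cartier and $(T,\Diff_T(B))$ is klt, as is the case
when $(Z,S+B)$ is plt;
\item[(b)] $[\omega_A]$ is a rational multiple of $[P]$ in $\Cl(A)\otimes\Q$.
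\end{enumerate}
If $\sym(P)$ is Noetherian, then $\sym(P^*)$ is Noetherian.
\end{theorem}

A \emph{flipping contraction} of a $\Q$-factorial pair $(X,\Delta)$ is a
small projective birational morphism $f:X\to Z$ of normal varieties with
$\rho(X/Z)=1$ and $-(K_X+\Delta)$ ample over $Z$. It is a \emph{pl-flipping
contraction} if $(X,\Delta)$ is plt, $S=\lfloor\Delta\rfloor$ is a prime
divisor, and $-S$ is ample over $Z$. From Theorem~\ref{main} we obtain:

\begin{theorem}\label{flips}
Work over an algebraically closed field of characteristic $p>5$, and allow
boundaries with arbitrary rational coefficients.
\begin{enumerate}
\item The flip of every pl-flipping contraction of dimension four exists.
\item Assume that four-dimensional pairs have projective log resolutions which
are isomorphisms over the simple normal crossing locus. Then the flip of every
flipping contraction of a $\Q$-factorial klt pair of dimension four exists.
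\end{enumerate}
\end{theorem}

Theorem~\ref{main} and part (1) are unconditional. The closest earlier result
that we know is due to Hacon and Witaszek \cite{HW2}. They construct fourfold
pl-flips with standard coefficients when the reduced boundary has a second
component which is ample over $Z$. Like Hacon and Xu \cite{HX}, they lift
sections from $S$ by means of relative F-regularity. In general this is
unavailable in every characteristic, see Example~\ref{segre}.

Our proof studies the ring $G=\bigoplus_{j\in\Z}A(jS)/A((j-1)S)$, which is
preserved by a Frobenius map. We first show that $G$ contains a nonzero ideal
$\fc$ of a Noetherian normal ring $G'\supseteq G$. Next, F-regularity is used
in codimension two only, to show that $\fc$ may be taken of height at least
three. Local cohomology then shows that $G$ and $G'$ agree in large degrees.

Several ideas are borrowed. Restricted algebras, saturation, and the use of
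Diophantine approximation are due to Shokurov \cite{Sh}, see also
\cite{Co,HM}. The induction in Proposition~\ref{tower}, in which one ample
divisor is carried along indefinitely, is modeled on Siu's proof of the
invariance of plurigenera \cite{Siu}, and it obtains global generation from
Frobenius and regularity as in \cite{Kr}. We use F-adjunction from
\cite{Sc,HX}. The last step is in the spirit of Grothendieck's local Lefschetz
theorems. As in \cite{Wa,Si}, we work with a graded algebra whose canonical
class is trivial up to torsion.

\section{Preliminaries}

The field $k$ is algebraically closed of characteristic $p>5$, and varieties
are quasi-projective over $k$. For a Weil divisor $D$ on $\Spec A$ we put
$A(D)=\{f:\dv f+D\ge0\}$. Thus $\sym(P)=\bigoplus_{j\ge0}A(-jS)$ and
$\sym(P^*)=\bigoplus_{j\ge0}A(jS)$. A prime divisor over a variety is
identified with its valuation $w$, and $w(M)$ denotes the least value of $w$
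on a module $M$. We write snc for simple normal crossing.

\begin{definition}
A \emph{form of weight $N\ge1$} on a function field $\K$ is a nonzero element
$\eta$ of $(\det\Omega_{\K/k})^{\otimes N}$. On each normal model $Y$ of $\K$
we put $\Delta_\eta=-\frac1N\dv\eta$, so that $K_Y+\Delta_\eta\sim_\Q0$. The
log discrepancy of a divisor $w$ is $a(w)=1+w(\eta)/N$.
\end{definition}

If $a(w)=0$, then $\eta$ has a residue $\res\eta$, a form of weight $N$ on the
residue field of $w$. We ignore its sign. When $\Delta_\eta=S+B$, the divisor
$\Delta_{\res\eta}$ on the normalization of $S$ is the different of $B$, see
\cite[Section 4.1]{Ko}.

Suppose that $N$ is prime to $p$. After replacing $\eta$ by a power, we have
$N=q-1$ with $q=p^e$. Then $\eta$ defines a $p^{-e}$-linear map
$$
\phi_\eta:\K\to\K,\qquad \phi_\eta(f)=C^e(f\theta^q/\eta)/\theta ,
$$
where $C$ is the Cartier operator and $\theta$ is any form of weight one. The
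following facts about $\phi=\phi_\eta$ are standard, see \cite{Sc}.

\begin{enumerate}
\item[(F1)] $\phi$ preserves $\O_Y$ if and only if $\Delta_\eta\ge0$ on $Y$.
\item[(F2)] If $a(w)=0$, then $\phi$ preserves the valuation ring of $w$ and
its maximal ideal, and it induces $\phi_{\res\eta}$ on the residue field.
\item[(F3)] Let $R$ be an affine domain with fraction field $\K$ which is
preserved by $\phi$. There is a smallest nonzero ideal $\tau$ with
$\phi(\tau)\subseteq\tau$. If $R$ is normal, $V(\tau)$ is the locus where
$(R,\Delta_\eta)$ is not strongly F-regular.
\item[(F4)] Let $Y$ be smooth, and let $D$ be a $\Q$-divisor such that $\{D\}$
and $\Delta_\eta$ are supported on an snc divisor. For $c\in\K^\times$ and
$i\gg0$,
$$
\phi^i\bigl(c\,\O_Y(\lfloor q^iD\rfloor)\bigr)\supseteq
\O_Y(\lceil D-\Delta_\eta\rceil).
$$
\end{enumerate}
Fact (F4) is the strong F-regularity of the snc pair $(Y,\{\Delta_\eta-D\})$.

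Threefolds have projective log resolutions \cite{CP}. The assumption $p>5$
enters through the following known results.

\begin{theorem}\label{known}
\begin{enumerate}
\item A two-dimensional klt local ring which is essentially of finite type
over $k$ is strongly F-regular \cite{Ha,ST}.
\end{enumerate}
Let $(T,\Delta)$ be a klt pair of dimension three, with $\Delta\ge0$.
\begin{enumerate}
\setcounter{enumi}{1}
\item It has a crepant $\Q$-factorial terminal model $\widetilde T\to T$. If
$T$ is affine, then for Weil divisors $D_1,\dots,D_r$ on $\widetilde T$, the
ring $\bigoplus_{n\in\Z^r}H^0(\widetilde T,\sum n_iD_i)$ is finitely generated
\cite{Bi,BW}.
\item If $D$ is a Weil divisor and $D+\Delta'$ is $\Q$-Cartier for some
$0\le\Delta'\le\Delta$, then $\O_T(D)$ is Cohen-Macaulay \cite{BK}, see also
\cite{ABL}.
\item If $T\to Z$ is projective, $L$ is nef over $Z$, and $L-K_T-\Delta$ is
ample over $Z$, then $L$ is semiample over $Z$ \cite{BW}.
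\end{enumerate}
\end{theorem}

The finite generation in (2) is the usual consequence of the existence and
finiteness of minimal models together with base point freeness, since
$\widetilde T$ is of Fano type over $T$.

\section{Graded rings preserved by a Frobenius map}\label{sec:graded}

In this section $T$ is a normal affine threefold with function field $\K$, and
$\eta$ is a form of weight $q-1$ such that $\Delta_\eta\ge0$ on $T$ and
$(T,\Delta_\eta)$ is klt. We write $\phi=\phi_\eta$, and $\Delta=\Delta_\eta$
on every model. Let
$$
G=\bigoplus_{j\in\Z}G_ju^j\subseteq\K[u,u^{-1}]
$$
be a graded ring with the following properties: $G_0$ is an affine domain with
normalization $\O(T)$, each $G_j$ is a nonzero finitely generated
$G_0$-module, and
$$
\phi(G_{qj})\subseteq G_j\qquad\text{for all }j\in\Z .
$$
We do not assume that $G$ is Noetherian. Let $\overline G$ be its integral
closure in $\K[u,u^{-1}]$.

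\begin{lemma}\label{test}
There is a nonzero $c_0\in G_0$ with $c_0\overline G\subseteq G$.
\end{lemma}

\begin{proof}
Take $c_0\ne0$ in the ideal $\tau\subseteq G_0$ of (F3). Let
$f\in\overline G_j$. As $G[fu^j]$ is a finite $G$-module, there is a nonzero
$c\in G_0$ with $cf^l\in G_{lj}$ for all $l\ge0$. For $r\in G_0$ and $i\ge0$
we get $f\phi^i(cr)=\phi^i(crf^{q^i})\in G_j$. The ideal
$\sum_i\phi^i(cG_0)$ is nonzero and preserved by $\phi$, so it contains $c_0$.
\end{proof}

Let $W$ be the set of prime divisors on a terminal model $\widetilde T$. Every
other divisor $w$ over $T$ has $a(w)>1$. For $w\in W$ put
$$
\sigma_w(j)=\lim_{m\to\infty}\frac{w(G_{mj})}m=\inf_{m\ge1}\frac{w(G_{mj})}m .
$$
The limit exists by subadditivity, and it is finite because
$w(G_j)+w(G_{-j})\ge0$. The function $\sigma_w$ is subadditive, and is linear
on $j\ge0$ and on $j\le0$. Fix a finite set $\Sigma\subset W$ outside of which
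$a(w)=1$ and $w(G_1)=w(G_{-1})=0$. For $w\in W\setminus\Sigma$ we then have
$w(G_j)=\sigma_w(j)=0$ for all $j$.

The next proposition takes the place of a vanishing theorem.

\begin{proposition}\label{tower}
Let $j\in\Z$ and $f\in\K^\times$, and suppose that
$$
w(f)>\sigma_w(j)-a(w)\qquad\text{for all }w\in W.
$$
Then there is a nonzero $c\in G_0$ with $cf^l\in G_{lj}$ for all $l\ge0$. In
particular, $w(f)\ge\sigma_w(j)$ for all $w\in W$.
\end{proposition}

\begin{proof}
Since $\Sigma$ is finite, there is an $m$ with $w(f)>w(G_{mj})/m-a(w)$ for all
$w\in W$. Choose a projective resolution $Y\to T$ on which
$G_{mj}\O_Y=\O_Y(mM)$ is invertible, and on which $M$ and $\Delta$ are
supported on an snc divisor. The $\Q$-divisor $M$ is nef over $T$. Let $H$ be
very ample on $Y$, and put $N=-\dv f$.

By the choice of $m$, the inequality $N\le\lceil M-\Delta\rceil$ holds along
those prime divisors of $Y$ which belong to $W$. Along the others $\Delta$ is
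negative. Hence there is an effective integral divisor $E$ with
\begin{equation}\label{E}
N-E\le\lceil M-\Delta\rceil\qquad\text{and}\qquad
E_{\rm red}\le\lceil-\Delta\rceil .
\end{equation}

Say that a $\Q$-divisor $D$ on $Y$ has \emph{level} $i\in\Z$ if
$\O_Y(lD)\subseteq\overline G_{li}\,\O_Y$ for some $l\ge1$ with $lD$ integral.
Levels add under sums of divisors. If $D$ has level $i$, so does every smaller
divisor. The divisor $M$ has level $j$. Since $Y\to T$ is proper, global
sections of $\mathfrak b\O_Y$ are integral over $\mathfrak b$ for every
fractional ideal $\mathfrak b$. Thus, if $D$ has level $i$, then
$H^0(Y,\lfloor lD\rfloor)\subseteq\overline G_{li}$ for all $l\ge1$, and
Lemma~\ref{test} gives
\begin{equation}\label{sections}
c_0H^0(Y,\lfloor lD\rfloor)\subseteq G_{li}.
\end{equation}

\emph{Claim. Suppose that $D$ has level $i$, that $\{D\}$ is supported on the
snc divisor, and that $D-3H$ is ample. Then $\lceil D-\Delta\rceil$ has level
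$i$.}

For $n\gg0$ consider $\mathcal F=F^{ne}_*\O_Y(\lfloor q^nD\rfloor)$, where $F$
is the Frobenius morphism. By Serre vanishing,
$$
H^s(Y,\mathcal F(-sH))=H^s(Y,\lfloor q^n(D-sH)\rfloor)=0\qquad(1\le s\le3).
$$
So $\mathcal F$ is $0$-regular, hence globally generated. The map
$\phi^n(c_0\,\cdot)$ is $\O_Y$-linear on $\mathcal F$. By \eqref{sections} it
sends global sections into $\phi^n(G_{q^ni})\subseteq G_i$, and by (F4) its
image contains $\O_Y(\lceil D-\Delta\rceil)$. This proves the claim.

Choose an integral divisor $L$ with $H^0(Y,L)\neq0$ such that $L-E'-3H$ is
ample for all integral $E'$ with $0\le E'\le E$. After subtracting the divisor
of a suitable element of $\O(T)$, we may assume that $L\le0$, so that $L$ has
level $0$. We prove by induction that $lN+L$ has level $lj$ for all $l\ge0$.
Note that $N$ is principal, so it does not affect ampleness.

Suppose that $lN+L$ has level $lj$. The claim, applied to $lN+L+M$, and
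\eqref{E} show that $(l+1)N+L-E$ has level $(l+1)j$. Now suppose that
$D=(l+1)N+L-E'$ has level $(l+1)j$, where $0<E'\le E$ is integral. The claim
shows that
$$
\lceil D-\Delta\rceil=D+\lceil-\Delta\rceil\ge D+E'_{\rm red}
$$
has the same level. So $E'$ may be replaced by $E'-E'_{\rm red}$. After
finitely many such steps $E'=0$, which completes the induction.

Finally, take $0\ne g\in H^0(Y,L)$. Then $gf^l\in H^0(Y,lN+L)$, and by
\eqref{sections} the element $c=c_0g$ has the required property.
\end{proof}

Define a normal graded domain $G'=\bigoplus_jG'_ju^j\supseteq G$ by
$$
G'_j=\{f\in\K: w(f)\ge\sigma_w(j)\text{ for all }w\in W\}.
$$
Let $\fc=\{y\in G':yG'\subseteq G\}$ be the conductor. It is a homogeneous
ideal of both rings.

\begin{theorem}\label{fg}
The ring $G'$ is finitely generated over $G_0$, and $\fc\ne0$.
\end{theorem}

\begin{proof}
For $n\in\Z^\Sigma$ put $C_n=H^0(\widetilde T,-\sum_{w\in\Sigma}n_ww)$. Let
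$\mathcal M$ be the semigroup of those $n$ for which some $f\in C_n$ has
$w(f)=n_w$ for all $w\in\Sigma$. By Theorem~\ref{known}(2), the ring
$\bigoplus C_n$ has finitely many homogeneous generators $g_i$, of degrees
$\nu_i$. Put
$$
o_w(n)=\min\Bigl\{\sum\lambda_iw(g_i):\ \lambda_i\ge0,\
\sum\lambda_i\nu_i=n\Bigr\}.
$$
These functions are convex and rationally piecewise linear. So the
inequalities $o_w(n)\le n_w$, $w\in\Sigma$, define a rational polyhedral cone
$\mathcal P\supseteq\mathcal M$. Taking general linear combinations of
monomials in the $g_i$, we see that every rational point of $\mathcal P$ has a
multiple in $\mathcal M$. Hence $\mathcal P$ is spanned by finitely many
elements of $\mathcal M$, and $\mathcal P\cap d\,\Z^\Sigma\subseteq\mathcal M$
for some $d\ge1$.

We show that $s=(\sigma_w(1))_{w\in\Sigma}$ is rational. A general element of
$G_m$ shows that $(w(G_m))_{w\in\Sigma}\in\mathcal M$, so $s\in\mathcal P$.
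Choose $\varepsilon>0$ smaller than all $a(w)$, $w\in\Sigma$, and so small
that an integral vector within $\varepsilon$ of $\mathcal P$ lies in
$\mathcal P$. Suppose that $j\ge1$ and $n\in d\,\Z^\Sigma$ satisfy
$\|n-js\|_\infty<\varepsilon$. Then $n\in\mathcal M$, and
Proposition~\ref{tower} gives $n_w\ge js_w$ for all $w\in\Sigma$. The closure
of $\{js:j\ge1\}$ in the torus $\mathbb R^\Sigma/d\,\Z^\Sigma$ is a subgroup,
and we have shown that near $0$ it lies in a single orthant. Being symmetric,
it is discrete, and hence finite. So $s$ is rational.

Therefore $\bigoplus_{j\ge0}G'_j$ is the section ring of a $\Q$-divisor on
$\widetilde T$, and it is finitely generated by Theorem~\ref{known}(2). The
same argument applies for $j\le0$. Let $y_1,\dots,y_r$ be homogeneous
generators of $G'$ over $G_0$. By Proposition~\ref{tower} there are nonzero
$c_i\in G_0$ with $c_iy_i^l\in G$ for all $l$. Then $c_1\cdots c_r\in\fc$.
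\end{proof}

\begin{lemma}\label{conductor}
A $p^{-e}$-linear map $\psi$ of $\K(u)$, for any $e\geq1$, which preserves $G$
also preserves $\fc$ and $G'$.
\end{lemma}

\begin{proof}
Let $c\in\fc$ and $y\in G'$. Then $\psi(c)y=\psi(cy^{p^e})\in G$, so
$\psi(\fc)\subseteq\fc$. Also $c\psi(y)=\psi(c^{p^e}y)\in\fc$, so
$\psi(y)\fc\subseteq\fc$. Since $G'$ is Noetherian and normal,
$\psi(y)\in G'$.
\end{proof}

Let $\hat\eta=\eta\wedge(du/u)^{q-1}$, a form on $\K(u)$. The map
$\phi_{\hat\eta}$ sends $fu^j$ to $\phi(f)u^{j/q}$ if $q\mid j$, and to $0$
otherwise. It preserves $G$, hence also $\fc$ and $G'$.

\begin{proposition}\label{klt}
\begin{enumerate}
\item The pair $(\Spec G',\Delta_{\hat\eta})$ is klt, and $\height\fc\ge2$.
\item If $y\in G'$ is homogeneous of nonzero degree, then $G'_y$ is
Cohen-Macaulay.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $Y$ be a log resolution of $(T,\Delta)$. On $Y\times\mathbb P^1$ we
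have
$$
\Delta_{\hat\eta}=\Delta\times\mathbb P^1+Y\times\{0\}+Y\times\{\infty\}.
$$
This divisor has snc support, and its two components of coefficient one are
disjoint. So every other divisor over $Y\times\mathbb P^1$ has positive log
discrepancy. A divisor over $\Spec G'$ has a center on $T$, hence on
$Y\times\mathbb P^1$. It is neither of these two components, because $G'_1$
and $G'_{-1}$ are nonzero. Thus the pair is klt. In particular it is strongly
F-regular in codimension one, and (F3) gives $\height\fc\ge2$.

(2) Write $y=gu^r$, let $U$ be the spectrum of the degree zero part of $G'_y$,
and put $D=-\frac1r\dv g$ on $U$. By normality, the degree $j$ part of $G'_y$
is $H^0(U,\lfloor jD\rfloor)u^j$. As $\phi_{\hat\eta}$ preserves $G'_y$, we
have $\phi^i(\O_U(\lfloor q^ijD\rfloor))\subseteq\O_U(\lfloor jD\rfloor)$.
Applying (F4) near the generic point of each prime divisor of $U$, we get
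$\lceil jD-\Delta\rceil\le\lfloor jD\rfloor$, that is,
$$
0\le\{jD\}\le\Delta\qquad\text{on }U.
$$
Since $U\to T$ is a birational morphism, $(U,\Delta)$ is a klt threefold. By
Theorem~\ref{known}(3) each $\O_U(\lfloor jD\rfloor)$ is Cohen-Macaulay. Hence
$G'_y$ is a maximal Cohen-Macaulay module over $\O(U)[y,y^{-1}]$.
\end{proof}

\section{Examples}

For every $p$ there is a klt del Pezzo surface $V$ which is not globally
F-split \cite{CTW}. Its anticanonical ring
$C=\bigoplus_{n\ge0}H^0(V,-nK_V)$ is a three-dimensional klt ring with
$\omega_C\cong C(-1)$, and $C$ is not F-pure.

\begin{example}\label{segre}
Let $A=\bigoplus_nC_n\otimes k[s,t]_n$ be the Segre product of $C$ and a
polynomial ring, and let $P=tC[s,t]\cap A$. Then $A/P\cong C$ and
$K_Z+S\sim0$, and the different is zero. The algebra $\sym(P)$ is isomorphic
to $\bigoplus_{m\le n}C_n\otimes k[s,t]_m$, which is Noetherian. So the
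hypotheses of Theorem~\ref{main} hold. However $C$ is a direct summand of $A$,
so $A$ is not F-pure.
\end{example}

The next example shows that the results of Section~\ref{sec:graded} cannot by
themselves give the finite generation of $G$.

\begin{example}
Let $\eta$ be the $(p-1)$st power of a generator of $\omega_C$, and let
$\tau\subsetneq C$ be the ideal of (F3). Put $G_j=C$ for $j\le0$ and
$G_j=\tau$ for $j>0$. This ring satisfies the hypotheses of
Section~\ref{sec:graded}, and $G'=C[u,u^{-1}]$. The elements of degree at most
$m$ generate only elements of $\tau^2u^j$ in degrees $j>m$. Hence $G$ is not
Noetherian.
\end{example}

\section{Symbolic Rees algebras in dimension four}

We need a version of Zariski's main theorem with no Noetherian hypothesis.

\begin{lemma}\label{zmt}
Let $(\O,\mathfrak n)$ be an integrally closed local domain containing $k$,
whose fraction field is finitely generated of transcendence degree $d+2$.
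Suppose that $\O/t\O$ is a discrete valuation ring for some $t\ne0$, and that
$\O/\mathfrak n$ is finitely generated of transcendence degree $d$. Then $\O$
is regular and essentially of finite type over $k$.
\end{lemma}

\begin{proof}
The ideal $\mathfrak n$ is generated by a regular sequence $t,y$. So the
associated graded ring is a polynomial ring in two variables, and the
completion $\widehat\O$ is regular of dimension two. Lifting a transcendence
basis of $\O/\mathfrak n$ gives a subfield $k'\subset\O$, over which $t$ and
$y$ are algebraically independent. Take the integral closure of $k'[t,y]$ in
the fraction field of $\O$, and let $\O_1\subseteq\O$ be its localization at
the contraction of $\mathfrak n$. Then $\O_1$ is essentially of finite type,
and $\widehat\O_1$ is a normal domain of dimension two. The map
$\widehat\O_1\to\widehat\O$ is finite, and is injective by dimension.

Let $a/b\in\O$ with $a,b\in\O_1$. Then $a/b$ is integral over $\widehat\O_1$,
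so $a\in b\widehat\O_1\cap\O_1=b\O_1$. Hence $\O=\O_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Step 1: the ring $G$.} The assertion is local on $Z$, so we may assume
that $S+B=\Delta_{\eta_B}$ for a form $\eta_B$. Since $Z$ is affine, there is
a form $\theta$ of weight one such that $\Delta_\theta-S$ is effective and
does not contain $S$. Put $\eta=\eta_B^{pi}\theta$. Its weight is prime to
$p$, and $\Delta_\eta$ is a convex combination of $S+B$ and $\Delta_\theta$
which tends to $S+B$ as $i$ grows. Using a log resolution of $T$, fix $i$ such
that $(T,\Delta_{\res\eta})$ is klt. Replace $\eta$ by a power of weight
$q-1$.

Consider the graded rings
$$
R=\bigoplus_{j\in\Z}A(jS)\,t^j,\qquad G=R/tR .
$$
Let $x$ generate $PA_P$, and let $\K$ be the function field of $T$. Then
$G=\bigoplus G_ju^j\subseteq\K[u,u^{-1}]$, where $u$ is the class of $t/x$ and
$G_j$ is the image of $x^jA(jS)\subseteq A_P$ in $\K$. By (F1), $\phi_\eta$
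maps $A(qjS)$ into $A(jS)$. By (F2), $\phi_{\res\eta}$ maps $G_{qj}$ into
$G_j$. So the results of Section~\ref{sec:graded} apply to $G$ and $\res\eta$.
We obtain a four-dimensional normal affine domain $G'\supseteq G$ with
conductor $\fc$ of height at least two.

\medskip
\emph{Step 2: $G'$ is klt with zero boundary.} The ring $R$ is the ring of
functions on the smooth variety
$$
\widehat Z=\Spec_{Z_{\rm reg}}\bigoplus_{j\in\Z}\O(jS),
$$
a $\mathbb G_m$-bundle over $Z_{\rm reg}$. So $R$ is the Krull domain defined
by the prime divisors of $\widehat Z$. The divisor of $t$ is the preimage
$\widehat S$ of $S$. For a form $\omega$ of weight $N$ on $Z$, put
$\hat\omega=\omega\wedge(dt/t)^N$. Its divisor on $\widehat Z$ is the pullback
of $\dv\omega$. The residue of $\hat\eta$ along $\widehat S$ is
$\res\eta\wedge(du/u)^{q-1}$, which is the form of Proposition~\ref{klt}.

By (b) there is a form $\omega$, of weight $N$ say, whose divisor is a
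multiple of $S$. Multiplying $\hat\omega$ by a power of $t$ gives a form $\xi$
with $\Delta_\xi=\widehat S$. Let $\zeta=\res\xi$. We claim that
$\dv\zeta=0$ on $\Spec G'$.

Let $\mathfrak p$ be a height one prime of $G'$, and let $\O$ be the
localization of $R$ at the preimage of $\mathfrak p$. As
$\fc\not\subseteq\mathfrak p$, we have $\O/t\O=G'_{\mathfrak p}$. By
Lemma~\ref{zmt}, $\O$ is regular and essentially of finite type. Since $\O$ is
a localization of the Krull domain $R$, each of its height one primes
corresponds to a prime divisor of $\widehat Z$. Hence $t^N\xi$ generates the
$N$th power of the canonical module of $\O$. Its residue $\zeta$ therefore has
order zero at $\mathfrak p$, which proves the claim.

Comparing divisors on $\widehat Z$, we have $\xi^{q-1}=h\,\hat\eta^N$ with
$h\in R\setminus tR$. Thus $\zeta^{q-1}=\bar h\,(\res\hat\eta)^N$ with
$0\ne\bar h\in G$. So at every divisor over $\Spec G'$, the log discrepancy of
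$\zeta$ is at least that of $\res\hat\eta$, which is positive by
Proposition~\ref{klt}(1). Hence $(\Spec G',0)$ is klt.

\medskip
\emph{Step 3: $\height\fc\ge3$.} Suppose that a height two prime $\mathfrak q$
of $G'$ contains $\fc$. By Step 2 and Theorem~\ref{known}(1),
$G'_{\mathfrak q}$ is strongly F-regular. Write $\xi=g\,\hat\theta^N$ with
$g\in R\setminus tR$, and consider the forms $\xi_i=\xi^{pi}\hat\theta$. Their
weights are prime to $p$, and $\Delta_{\xi_i}$ is effective on $\widehat Z$
with coefficient one along $\widehat S$. By (F1) and (F2), the map
$\phi_{\res\xi_i}$ preserves $G$. By Lemma~\ref{conductor} it preserves $G'$
and $\fc$. So by (F3), the pair given by
$$
\Delta_{\res\xi_i}=\frac{\dv\bar g}{N(piN+1)}
$$
is not strongly F-regular at $\mathfrak q$. For large $i$ this contradicts the
strong F-regularity of $G'_{\mathfrak q}$.

\medskip
\emph{Step 4: $G'/G$ is a finite $A$-module.} We use Grothendieck's finiteness
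theorem \cite[9.5.2]{BS} in the following form: if $I$ is an ideal of height
at least three in a normal affine domain, then the second local cohomology
module of that domain with support in $I$ is finitely generated.

Thus $H^2_\fc(G')$ is a finite $G'$-module. By Step 3 and
Proposition~\ref{klt}(2), it vanishes on inverting any homogeneous element of
nonzero degree. It is therefore finite over $G'_0=\O(T)$, hence over $A$.

Let $\fC\subseteq R$ be generated by $t$ and by homogeneous lifts of finitely
many generators of the $G'$-ideal $\fc$. Then $\fc^2\subseteq\fC G\subseteq\fc$.
As $R$ is not yet known to be Noetherian, local cohomology over $R$ is defined
by \v Cech complexes. Since $\fc$ kills $G'/G$, and $G'$ is normal,
$$
H^1_\fC(G)=G'/G\qquad\text{and}\qquad H^2_\fC(G)=H^2_\fc(G').
$$
Put $H=H^2_\fC(R)$. Multiplication by $t$ on $R$ gives an exact sequence
\begin{equation}\label{les}
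H^1_\fC(R)\to G'/G\to H\xrightarrow{\ t\ }H\to H^2_\fc(G').
\end{equation}

We now use that $\sym(P)$ is Noetherian. The morphism
$X=\Proj\sym(P)\to Z$ is small, and $-S$ is an ample $\Q$-Cartier divisor on
$X$. For a sufficiently divisible $m>0$, let $a_1,\dots,a_r$ generate the
$A$-module $R_{-m}$, and put $\fa=(a_1,\dots,a_r)R$. The open sets $X_{a_i}$
form an affine cover of $X$, and $R_{a_i}=\bigoplus_jH^0(X_{a_i},jS)$ is a
normal affine domain. Since $R=\bigoplus_jH^0(X,jS)$,
\begin{equation}\label{serre}
H^0_\fa(R)=H^1_\fa(R)=0,\qquad H^2_\fa(R)=\bigoplus_{j\in\Z}H^1(X,\O_X(jS)).
\end{equation}
The last module is zero in degrees $j\ll0$ by Serre vanishing.

Let $a$ be one of the $a_i$. The ring $G_a$ is Noetherian and $\fc\neq0$, so
$G'_a$ is finite over $G_a$. By Step 3, $\fC R_a$ has height at least four, or
is the unit ideal. So $H^s_\fC(R)_a=0$ for $s\le1$, and $H_a$ is a finite
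$R_a$-module, which is killed by a power of $t$. But $H^2_\fc(G')_a=0$, so $t$
acts surjectively on $H_a$ by \eqref{les}. Hence $H_a=0$.

It follows that $H^s_\fC(R)=H^s_{\fC+\fa}(R)$ for $s\le2$. The spectral
sequence $H^i_\fC H^j_\fa(R)\Rightarrow H^{i+j}_{\fC+\fa}(R)$ and
\eqref{serre} then give
$$
H^1_\fC(R)=0\qquad\text{and}\qquad H\subseteq H^2_\fa(R).
$$
So the graded module $H$ vanishes in very negative degrees. By \eqref{les},
$H/tH$ is finite over $A$. The graded form of Nakayama's lemma shows that $H$
is finite over the Noetherian ring $A[t]$. Therefore the kernel of $t$ on $H$,
which is $G'/G$, is finite over $A$.

\medskip
\emph{Step 5: conclusion.} By Step 4, the finitely generated $A$-algebra
$\bigoplus_{j\ge0}G'_j$ is finite over $\bigoplus_{j\ge0}G_j$. By the
Artin-Tate lemma the latter ring is finitely generated over $A$. Since
$G_j\cong R_j/tR_{j-1}$, induction on $j$ shows that lifts of its generators,
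together with $t$, generate $\bigoplus_{j\ge0}R_j=\sym(P^*)$.
\end{proof}

\section{An application to flips}

We first record a standard consequence of Keel's theorem.

\begin{lemma}\label{keel}
Let $(X,S+B)$ be a $\Q$-factorial plt pair of dimension four, projective over
$Z$, where $S=\lfloor S+B\rfloor$ is prime. Let $L$ be nef over $Z$, and
suppose that $L-(K_X+S+B)$ and $L-\varepsilon S$ are ample over $Z$ for some
$\varepsilon>0$. Then $L$ is semiample over $Z$.
\end{lemma}

\begin{proof}
By adjunction and Theorem~\ref{known}(4), $L$ is semiample over $Z$ on the
normalization of $S$. The normalization map is a universal homeomorphism
\cite{HW2}, so the same holds on $S$. On a fibre of $X\to Z$, every subvariety
on which $L$ is not big lies in $S$. Keel's theorem \cite{Ke} says that a nef
line bundle in characteristic $p$ is semiample if it is semiample on the union
of these subvarieties. So $L$ is semiample on every fibre, and in
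characteristic $p$ this implies that it is semiample over $Z$ \cite{CT}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flips}(1)]
Let $f:X\to Z$ be a pl-flipping contraction of $(X,S+B)$. We may assume that
$Z=\Spec A$. Let $P$ be the ideal of $f(S)$. As $f$ is small and $-S$ is
ample, $\sym(P)$ is Noetherian. By Lemma~\ref{keel}, a divisor which is
numerically trivial over $Z$ is $\Q$-linearly trivial over $Z$. So after
shrinking $Z$, both $K_X$ and $B$ are $\Q$-linearly equivalent to multiples of
$S$. This gives hypothesis (b), and $K_X+S+B\sim_\Q\lambda S$ with
$\lambda>0$.

To check (a), let $(Y,B_Y)$ be a log resolution of the klt pair
$(S^\nu,\Diff(B))$, with its crepant boundary. Choose $b\in[0,1)$ which bounds
the coefficients of $B_Y$ from above. Fix a finite-dimensional base point free
subsystem of $|-r(K_X+S+B)|$, for suitable $r$. Its members which do not
contain $S$ pull back to divisors on $Y$ whose multiplicities are bounded by
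some $\mu$. Let $D_1,\dots,D_l$ be general members, and put
$D=\frac1{rl}\sum D_i$. No four of the $D_i$ meet on $S$, so $D|_Y$ has
multiplicity at most $3\mu/(rl)$ at every point. This is less than $1-b$ for
large $l$, and then all log discrepancies of $(Y,B_Y+D|_Y)$ are positive.
Since $K_X+S+B+D\sim_\Q0$, hypothesis (a) holds with the boundary $f_*(B+D)$.

By Theorem~\ref{main}, $\bigoplus_{j\ge0}A(jS)$ is finitely generated. As
$\lambda>0$, its Proj is the flip.
\end{proof}

Part (2) follows by Shokurov's reduction to pl-flips, see \cite{Fu}. We recall
the argument to show that it needs no general contraction theorem. It uses
\emph{special termination}: in a sequence of flips of a $\Q$-factorial dlt
pair, the flipping loci are eventually disjoint from the reduced boundary. See
\cite{Fu} for the proof, and \cite{HW2} for fourfolds of characteristic $p>5$.

\begin{proof}[Proof of Theorem~\ref{flips}(2)]
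Let $(Y,\Theta)$ be a $\Q$-factorial dlt fourfold, projective and birational
over $Z$. Suppose that every $(K_Y+\Theta)$-negative curve over $Z$ lies in
$\lfloor\Theta\rfloor$. Then the cone theorem over $Z$, with its bound on the
length of extremal rays, follows by adjunction from the threefold cone theorem
\cite{BW}. Suppose further that a negative extremal ray is negative on a
component $S$ of $\lfloor\Theta\rfloor$. Decrease the other coefficients
slightly, so that the pair becomes plt. Lemma~\ref{keel}, applied to the
divisors supporting the ray, gives its contraction. If this is small, its flip
exists by part (1). So a minimal model program can be run as long as its rays
are of this kind, and it ends by special termination.

Now let $X\to Z$ be a flipping contraction of a $\Q$-factorial klt pair
$(X,\Delta)$, with $Z$ affine. Choose a reduced principal divisor $H$ on $Z$
which has no component in common with $\Delta$, contains the non-snc locus of
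$(Z,\Delta)$, and has a component whose transform on $X$ is ample. Let
$Y\to X$ be a log resolution of $(X,\Delta+H)$ which is an isomorphism outside
$H$. Let $E$ be its reduced exceptional divisor, and let $\Delta_Y$ and $H_Y$
be the strict transforms.

The pullback of $H$ is numerically trivial over $Z$, and its support $H_Y+E$
contains every curve contracted over $Z$. Its components span $N^1(Y/Z)$. So
every extremal ray is negative on some component of $H_Y+E$. These properties
persist under the steps of a minimal model program. We may therefore run a
program over $Z$ until $K_Y+\Delta_Y+E+H_Y$ is nef.

Next run a $(K_Y+\Delta_Y+E)$-program with scaling of $H_Y$. At each step a
negative curve or ray is positive on $H_Y$, hence negative on a component of
$E$. So this program also exists and ends, on a model $X^+$ where
$K_{X^+}+\Delta^++E^+$ is nef over $Z$.

On a common birational model, the pullback of $K_{X^+}+\Delta^++E^+$ minus the
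pullback of $K_X+\Delta$ is nef and exceptional over $Z$. By the negativity
lemma it is $\le0$. Its coefficient along a component of $E^+$ would be a log
discrepancy of $(X,\Delta)$, which is positive. So $E^+=0$. Thus $X^+\to Z$ is
small, and $\rho(X^+/Z)\le1$. If $K_{X^+}+\Delta^+$ were numerically trivial
over $Z$, the negativity lemma would show that $K_X+\Delta$ is as well. Hence
$K_{X^+}+\Delta^+$ is ample over $Z$, and $X^+$ is the flip.
\end{proof}

\end{document}
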